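# Deletion codes beyond the Varshamov coefficient

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that there are binary codes of length $n$ correcting two deletions with redundancy $(\sqrt7+o(1))\log_2 n$, where $\sqrt7=2.645\ldots$. The best previous coefficient was $3$, and the known lower bound is $2$. For every fixed $t\ge2$, we also prove that $t$ deletions can be corrected with a coefficient strictly below the previous record of $2t-1$. Both results extend to bursts of deletions and insertions. The method makes algebraic Hamming-metric constructions usable against deletions: the redundancy is the maximum of an algebraic cost and a synchronization cost, rather than their sum.

## 1. Introduction

Words are binary and logarithms are to base 2. A *factor* of a word is a contiguous subword. The redundancy of a code $\mathcal C\subseteq\{0,1\}^n$ is $n-\log|\mathcal C|$.

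Fix a finite nonempty set $\mathcal B$ of positive integers, with maximum $b$. An *edit* inserts or deletes a factor whose length belongs to $\mathcal B$. Let $d(x,y)$ be the least number of edits taking $x$ to $y$. Let $r_t(n)$ be the least redundancy of a code whose pairwise distances exceed $2t$. Such a code corrects any $t$ edits.

The case $\mathcal B=\{1\}$ is the classical problem of correcting $t$ deletions. The cases $\{b\}$ and $\{1,\dots,b\}$ are the consecutive-burst models of Schoeny, Wachter-Zeh, Gabrys and Yaakobi [9]. They corrected one burst of exactly $b$ deletions with redundancy $(1+o(1))\log n$ and asked for codes correcting several bursts.

### Previous results

For $t$ deletions, Levenshtein [8] proved in 1965 that
$$t\log n-O(1)\le r_t(n)\le 2t\log n+O(1).$$
Alon, Bourla, Graham, He and Kravitz [1] lowered the upper bound by $\log\log n$. Efficient codes with coefficient $2t$ were given by Guruswami and Håstad [7] for $t=2$. They are now known for all $t$; see Gabrys, Singhvi and Yaakobi [6].

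The first improvement of the coefficient is due to En Gad [4], who proved
$$r_t(n)\le(2t-1)\log n+O(\log\log n)\qquad(t\ge2).$$
His theorem also covers bursts and substitutions. It is the analogue of Varshamov's bound in the Hamming metric and, to our knowledge, the best previous bound. He left open whether $2t-1$ is optimal, even for binary deletion codes.

### New results

We show that $2t-1$ is not optimal for any $t\ge2$.

**Theorem 1.** Let $\mathcal B=\{b\}$ for a fixed $b\ge1$. Then
$$r_2(n)\le(\sqrt7+o(1))\log n.$$
In particular, there are two-deletion-correcting codes of size at least $2^n/n^{\sqrt7+o(1)}$.

**Theorem 2.** Fix any $\mathcal B$ and any $t\ge2$. Let $r$ be the least prime exceeding $\max\{(2t-2)!,\,6t\}$. Then
$$r_t(n)\le\Big(2t-1-\frac1{2tr+1}+o(1)\Big)\log n.$$

Both theorems increase the known code size by a power of $n$. They are existence results and give no efficient encoder. They do not reach the lower-bound coefficient $t$, and the gain in Theorem 2 is small for large $t$.

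### Method and credits

We cut a word at rare *markers* into blocks of length about $n^\alpha$, and label each block by its opening marker. Two nearby words with the same markers differ at few labels, so algebraic parity checks can distinguish them.

The difficulty is that edits can change the markers. We design the markers so that, once their number is recorded, any undetected change of markers takes at least two edits. Such changes are rare. We then add a random term for each marker *to the existing parity checks*. This does not affect pairs with equal markers, and it randomizes all other pairs. The remaining conflicts are sparse enough to colour with a bounded number of colours.

For two deletions, this scheme turns a good hash for the blocks into a better hash for the whole word. Iteration gives the coefficients
$$4,\quad 3,\quad \tfrac83,\quad \tfrac{45}{17},\quad\dots\ \longrightarrow\ \sqrt7 .$$

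The idea of colouring the conflicts left by a random additive hash, and the use of repeat-free words, come from En Gad [4]. Cutting at patterns is standard in deletion coding; see for example [2]. Norm-form parity checks come from the work of Dumer [3] and of Yekhanin and Dumer [10], and Lemma 12 is essentially the construction of [10]. The single-burst code of [9] starts our induction.

## 2. A colouring lemma

Let $\Sigma=\prod_{\beta\in V}\Sigma_\beta$ be a finite product, whose elements we call *states*. A *rule* consists of a nonempty *support* $\Lambda\subseteq V$ and two assignments on $\Lambda$ that differ in every coordinate. It applies to any state carrying the first assignment, and replaces that assignment by the second.

A set of rules closed under reversal defines a graph on $\Sigma$. A walk in this graph is *connected* if the support of each step after the first meets the support of an earlier step.

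**Lemma 3.** Let $w,J\ge1$ and $K=\max\{wJ+1,(J+1)^2\}$. Suppose all supports have size at most $w$. Let $X$ be a state at which no connected walk of length at most $K$ visiting more than $J$ distinct states ends. Then the chromatic number of the component of $X$ is bounded in terms of $w$ and $J$ alone.

*Proof.* The *depth* of a rule is the least length of a walk from $X$ whose last step uses that rule. Consecutive steps with disjoint supports commute.

*Step 1: every finite depth is at most $J$.* Let $e_1,\dots,e_p$ be a shortest walk from $X$ ending with a given rule. The states immediately before its steps are distinct. Define
$$\operatorname{Anc}(i)=\{i\}\cup\bigcup\{\operatorname{Anc}(j): j<i,\ \text{the supports of } e_j,e_i\text{ meet}\}.$$
In this union it suffices to take, for each coordinate of $e_i$, the latest earlier step using that coordinate. So at most $w$ sets are needed.

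The steps in $\operatorname{Anc}(i)$ can be commuted to the front. They then form a walk from $X$ whose reverse is connected. By minimality, $\operatorname{Anc}(p)=\{1,\dots,p\}$. Thus the reverse of every shortest walk is connected.

If $p>J$, take the first $i$ with $|\operatorname{Anc}(i)|>J$. Then $|\operatorname{Anc}(i)|\le wJ+1$. These steps form an initial segment of a shortest walk, so they visit more than $J$ states. Reversing them contradicts the hypothesis.

*Step 2: each coordinate lies in boundedly many rules of finite depth.* We show by induction on $p\le J$ that each coordinate lies in at most $f_p=f_p(w,J)$ rules of depth at most $p$. We start with $f_0=0$.

Suppose that sufficiently many distinct rules of depth at most $p$ contain $\beta$. Choose a shortest walk $P_i$ for each. Let $\Lambda_i$ be the union of the supports in $P_i$, so that $|\Lambda_i|\le wp$. By the sunflower lemma [5], with repetitions allowed, we may pass to a large subfamily in which all intersections $\Lambda_i\cap\Lambda_j$ with $i\ne j$ equal one set $\Lambda_*$. This set contains $\beta$.

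Call a nonfinal step of $P_i$ *central* if its support meets $\Lambda_*$. Nonfinal steps have depth less than $p$, so the central steps come from a fixed set of at most $wp f_{p-1}$ rules. By pigeonhole, we can keep walks $P_0,\dots,P_J$ with the same ordered list of central steps. These steps are then supported inside $\Lambda_*$. The other nonfinal steps of $P_i$ are supported in $\Lambda_i\setminus\Lambda_*$, and these sets are disjoint.

Starting at $X$, perform the central steps once, together with all other nonfinal steps of $P_0,\dots,P_J$. At the resulting state $X'$, each of the $J+1$ final rules applies. Now walk from $X'$ as follows:

1. Perform and immediately undo each final rule.
2. Undo the nonfinal steps of $P_0$ in reverse order.
3. For each $i\ge1$, undo the noncentral nonfinal steps of $P_i$ in reverse order.

This walk is connected, because the final rules share $\beta$ and the reverse of each $P_i$ is connected. It has length at most $(J+1)^2$, visits more than $J$ states, and ends at $X$. This contradiction bounds $f_p$.

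*Step 3: colouring.* Put $f=f_J$. Each coordinate takes at most $f+1$ values in the component. Number these values by distinct elements of $\mathbb Z_{f+1}$.

Greedily partition $V$ into $wf+1$ groups so that no rule of finite depth has two coordinates in the same group. Colour a state by the sums of its numbers over the groups. Every edge changes one of these sums. ∎

## 3. Markers and blocks

Fix $0<\alpha\le1/2$, $0<\eta<\alpha$, an integer $\kappa$, and a large constant $A$. The results of this section hold for every $k\ge2$ with $kb\le\kappa$. Throughout, $n$ is large. Implicit constants may depend on all fixed parameters, and $\tilde O$ hides a constant power of $\log n$. Put
$$L=\lceil n^\alpha\rceil,\qquad M=\lfloor n^{\alpha+\eta}\rfloor,\qquad \ell=\lceil(A+4)\log n\rceil,\qquad m=2(\kappa+1)\ell .$$
Let $V$ be a set of *labels* with $n^{1-\alpha+\eta}\le|V|\le n$.

### 3.1 Candidate markers

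**Lemma 4.** There is a set $\mathcal P\subseteq\{0,1\}^m$ of density at least $(\log n)^{-O(1)}$ with the following properties.

(a) Distinct occurrences of members of $\mathcal P$ in a word never overlap.

(b) If $d(s,s')=1$, there are no $W,W'\in\mathcal P$ such that $W$ occurs in $s$ but not in $s'$, and $W'$ occurs in $s'$ but not in $s$.

*Proof.* Let $j=\lceil6\log m\rceil$. Let $\mathcal W$ consist of the words $0^jc1^j$ of length $m$ in which $c$ begins with $1$, ends with $0$, and has no run of length at least $j/3$. By a union bound, $\mathcal W$ has density at least $2^{-2j}/8$.

The initial $0^j$ of a second occurrence cannot start at a later position inside a word of $\mathcal W$. So $\mathcal W$ satisfies (a).

Suppose $W,W'\in\mathcal W$ violate (b). By symmetry, write $s=puz$ and $s'=pz$, with $|u|\le b$. Then $W$ occupies an interval $I$ of $s$ that meets $u$. The occurrence of $W'$ crosses the junction of $p$ and $z$. So it corresponds to an interval $I'$ of $s$ that contains $u$, with $u$ skipped.

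Suppose $I'$ starts at least $j$ positions after $I$. Its first position lies in $I$ and carries a zero, so it lies in the part $c$ of $W$. The $j$ positions starting there therefore lie in the part $c1^j$. All of them outside $u$ carry initial zeros of $W'$. This gives a run of at least $(j-b)/2\ge j/3$ zeros in $c$, a contradiction.

The set $\mathcal W$ is invariant under reversal followed by complementation. Hence $I'$ also cannot end $j$ or more positions before $I$. So the two starting positions differ by less than $j+b$.

Each of $W,W'$ therefore determines the other up to $m2^{O(j)}=\tilde O(1)$ possibilities. The graph of violating pairs on $\mathcal W$ thus has maximum degree $\tilde O(1)$. Take $\mathcal P$ to be a largest independent set. ∎

### 3.2 Regular words

We will choose a set $\mathcal M\subseteq\mathcal P$ of *markers* and a labelling $\lambda:\mathcal M\to V$. Write $\mu(x)$ for the set of markers occurring in $x$.

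Suppose the markers in $x$ are distinct and occur in the order $W_1,\dots,W_p$. Cut $x$ at their midpoints into *blocks* $B_0,\dots,B_p$. Introduce end symbols $W_0={\vdash}$ and $W_{p+1}={\dashv}$, and fix $\lambda(\vdash)$ arbitrarily. The *record* of $B_i$ is $(W_i,B_i,W_{i+1})$, and its label is $\lambda(W_i)$.

Let $X_\beta$ be the set of records of $x$ with label $\beta$. The tuple $(X_\beta)_{\beta\in V}$ is the *state* of $x$. It determines $x$, by following the records from $\vdash$. We write $Y_\beta$ for the corresponding sets of a word $y$.

Fix an order on the closing symbols, with $\dashv$ last. The *class word* $x^\beta$ is the concatenation of the blocks of label $\beta$, sorted by their closing symbols.

A word of length $m$ is *near* position $i$ of $x$ if it can be obtained from a factor starting at $i$ by at most $\kappa$ single-letter insertions and deletions. Only $\tilde O(1)$ words are near a given position. A position is *hot* if some marker is near it.

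Call $x\in\{0,1\}^n$ *regular* if it satisfies the following conditions, with constants fixed in Lemma 5.

- **(R1)** No word of length $\ell$ occurs twice in $x$.
- **(R2)** Every block has length $\tilde O(L)$.
- **(R3)** Every interval of $L$ positions contains $\tilde O(1)$ hot positions.
- **(R4)** For each $\beta$, at most $c_0$ markers of label $\beta$ are near positions of $x$.

A word near a position contains $\ell$ consecutive letters copied from $x$. So under (R1), *each word is near only $\tilde O(1)$ positions*. By (R2) and (R4), each class word of a regular word has at most $c_0+1$ blocks and length at most $M$.

**Lemma 5.** The constants, $\mathcal M$ and $\lambda$ can be chosen so that at most $2^nn^{-A-1}$ words of length $n$ are irregular.

*Proof.* Put each member of $\mathcal P$ into $\mathcal M$ independently with probability $1/L$. Choose the labels independently and uniformly, and let $x$ be uniform.

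Condition (R1) fails with probability at most $n^22^{-\ell}\le n^{-A-2}$.

Let $\delta$ be the density of $\mathcal P$, and consider $\lceil2\delta^{-1}L\log^2n\rceil$ consecutive disjoint windows of length $m$. By Chernoff's bound, at least $L\log^2n$ of them lie in $\mathcal P$, except with probability $e^{-\Omega(\log^2n)}$. Under (R1) these windows are distinct, so the probability that none is a marker is at most $e^{-\log^2n}$. A union bound gives (R2).

At most $\tilde O(L)$ words are near positions of a given interval of length $L$. Except with probability $e^{-\Omega(\log^2n)}$, only $\tilde O(1)$ of them are markers. Together with (R1), this gives (R3).

At most $\tilde O(n)$ words are near positions of $x$. Each is a marker of label $\beta$ with probability at most $n^{-1-\eta}$, independently. So (R4) fails with probability $\tilde O(n^{1-\eta c_0})$, which is below $n^{-A-2}$ for a large constant $c_0$.

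Averaging gives the required $\mathcal M$ and $\lambda$. ∎

Fix this choice from now on.

### 3.3 Nearby words

For regular $x,y$, put $\Lambda(x,y)=\{\beta:X_\beta\ne Y_\beta\}$.

**Lemma 6.** Let $x,y$ be regular with $d(x,y)\le k$.

(a) Each has at most $2k$ markers that the other lacks. Their common markers occur in the same order. Cutting at the midpoints of the common markers gives *pieces* $x=\sigma_0\cdots\sigma_p$ and $y=\sigma'_0\cdots\sigma'_p$ with $\sum_i d(\sigma_i,\sigma'_i)\le k$.

(b) $|\Lambda(x,y)|\le6k$.

(c) Let $z$ be a regular word whose state agrees with that of $x$ on $\Lambda(x,y)$. Then there is $z'\in\{0,1\}^n$ with $d(z,z')\le k$ such that, if $z'$ is regular, its state agrees with that of $y$ on $\Lambda(x,y)$ and with that of $z$ elsewhere.

(d) If $\mu(x)=\mu(y)$, then $\sum_\beta d(x^\beta,y^\beta)\le k$, and $x^\beta=y^\beta$ implies $X_\beta=Y_\beta$.

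*Proof.* (a) Fix a sequence of at most $k$ edits from $x$ to $y$. Call a factor of $x$ *intact* if none of its letters is deleted and nothing is ever inserted between its letters. Each edit spoils at most two previously intact markers. This and symmetry prove the first claim.

Every factor of length $m$ contains an intact factor of length at least $(m-kb)/(k+1)\ge\ell$. Choose one inside each common marker. By (R1) for $y$, the edits carry it to the same offset in the same marker of $y$.

Cut between two letters of each chosen factor. These cuts have the same order in both words, and no edit crosses a cut. So the distances between corresponding pieces sum to at most $k$.

It remains to move the cuts to the midpoints. This only adds or removes common prefixes and suffixes of corresponding pieces. Adding them cannot increase distance.

For removal, observe that if two nonempty words differ by one edit, they still do after their last letters are removed. Applying this repeatedly to a whole edit sequence gives $d(u,u')\le d(uz,u'z)$ whenever the right side is at most $k$ and $|u|>kb$. The same holds for prefixes. We add first and remove afterwards. The final pieces have length at least $m/2>kb$, so the inequality applies.

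(b) At most $k$ pieces change. By (a), they contain at most $3k$ records of each word.

(c) If $\sigma_i\ne\sigma'_i$, then no record in $\sigma_i$ is a record of $y$. Indeed, if $\sigma_i$ has several blocks, each of its records mentions a marker absent from $y$. If it has one block, sharing that record would force $\sigma_i=\sigma'_i$. The same holds with $x$ and $y$ exchanged.

Thus all records in changed pieces have labels in $\Lambda(x,y)$. Those of $x$ are therefore records of $z$. Since the markers of $z$ are distinct, each changed piece $\sigma_i$ occurs in $z$ as consecutive blocks between the same two markers or end symbols. These occurrences are disjoint.

Replace each of them by $\sigma'_i$ to obtain $z'$. This preserves the total length and uses at most $k$ edits. The markers at the cuts remain, and by Lemma 4(a) no other marker crosses a cut. So the records change exactly as claimed.

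(d) Here the pieces are the blocks, and corresponding blocks have the same opening and closing symbols. The inequality follows from (a).

Suppose $x^\beta=y^\beta$, and consider the first corresponding blocks in these class words that differ. One is a proper prefix of the other, so they are not the last blocks. Their closing symbol is therefore a marker, and both end with its first half. The longer block contains this half twice, contradicting (R1). ∎

Call $(x,y)$ an *exchange pair* if $x,y$ are regular, $d(x,y)\le k$, and each has a marker that the other lacks.

**Lemma 7.** Let $x$ be regular.

(a) For each $\beta$, there are $\tilde O(n^{k-1}/L)$ exchange pairs $(x,y)$ with $\beta\in\Lambda(x,y)$.

(b) For each set $\mu'$ of markers, there are $\tilde O(1)$ words $x^*$ with the following property. If $(x,y)$ is an exchange pair and $\mu(y)=\mu'$, then $d(x^*,y)\le k-2$ for one of these words.

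*Proof.* Fix a sequence of at most $k$ edits from $x$ to $y$, and keep the maximal intact factors of length at least $m$. This gives
$$x=z_0u_1z_1\cdots u_pz_p,\qquad y=z_0u'_1z_1\cdots u'_pz_p .$$
Each $z_i$ has length at least $m$, except that $z_0$ and $z_p$ may be empty.

The *site* $u_i$ has length $O(m)$ and becomes $u'_i$ through $k_i\ge1$ edits, where $\sum k_i\le k$. Given the starting position of a site, there are $\tilde O(1)$ possibilities for $(u_i,u'_i)$.

Extend $u_i$ and $u'_i$ by $m$ letters on each available side, obtaining $s_i$ and $s'_i$. Every marker in $\Delta=\mu(x)\triangle\mu(y)$ occurs in some $s_i$ or $s'_i$. Call a site *active* if such a marker occurs in its $s_i$ or $s'_i$. That marker is then near a position of $x$ within $O(m)$ of the site.

*The active sites receive at least two edits in total.* Otherwise there would be just one active site, with just one edit, and $s_i,s'_i$ would violate Lemma 4(b).

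For (b), the set $\Delta$ is fixed and has at most $4k$ members. Each is near $\tilde O(1)$ positions. So there are $\tilde O(1)$ possibilities for the active sites and their replacements. Let $x^*$ be the word obtained by making only these replacements.

For (a), take a large constant $c_1$. Let $Z$ be the set of positions within $c_1m$ of a hot position. Let $Z_\beta$ be the set of positions within $c_1m$ of a block of label $\beta$, or of a position that has a marker of label $\beta$ near it. By regularity, $Z_\beta$ is covered by $\tilde O(1)$ intervals of length $L$, and
$$|Z|=\tilde O(n/L),\qquad |Z_\beta|=\tilde O(L),\qquad |Z\cap Z_\beta|=\tilde O(1).$$

Every active site starts in $Z$. Also, some site starts in $Z_\beta$. Otherwise no marker of $\Delta$ has label $\beta$, and every block of label $\beta$ survives together with its adjacent markers. That would give $X_\beta=Y_\beta$.

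Up to logarithmic factors, restricting a site to $Z$ multiplies its $n$ possible positions by $1/L$, and restricting it to $Z_\beta$ multiplies them by $L/n$. The bound on $|Z\cap Z_\beta|$ shows that the two factors multiply even when they concern the same site.

If $p=k$, at least two sites are active, and the count is
$$\tilde O\big(n^k\cdot L^{-2}\cdot L/n\big)=\tilde O(n^{k-1}/L).$$
If $p<k$, at least one site is active, and the count is
$$\tilde O\big(n^{k-1}\cdot L^{-1}\cdot L/n\big)=\tilde O(n^{k-2}),$$
which is smaller. ∎

## 4. Handling changes of markers

A function *$k$-separates* a set of words if it takes different values on any two distinct members at distance at most $k$. If it takes $Q$ values and $2t$-separates at least half of $\{0,1\}^n$, then $r_t(n)\le\log Q+1$.

**Proposition 8.** Fix $C>0$, and let $A$ be sufficiently large in terms of $k,\eta,C$. Let $\mathcal X$ be a set of regular words omitting at most $2^nn^{-A}$ words of $\{0,1\}^n$. Let $G$ be a finite abelian group, and let
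$$H(x)=\sum_{\beta\in V}H_\beta(x^\beta)\in G$$
for some functions $H_\beta$. Assume the following, where $D\ge1$.

- **(S)** If $x,y\in\mathcal X$ are distinct, $d(x,y)\le k$ and $\mu(x)=\mu(y)$, then $H(x)\ne H(y)$.
- **(D)** For all $x\in\mathcal X$, $\mu'\subseteq\mathcal M$ and $g\in G$, at most $D$ words $y\in\mathcal X$ form an exchange pair with $x$ and satisfy $\mu(y)=\mu'$ and $H(y)=g$.

Choose $\xi:\mathcal M\to G$ uniformly at random, and put
$$\tilde H(x)=H(x)+\sum_{W\in\mu(x)}\xi(W).$$
With probability at least $3/4$, there is a function $\varphi$ taking
$$O\Big(n^\eta\max\Big\{D,\ \frac{n^{k-1}}{L|G|}\Big\}\Big)$$
values such that $(\tilde H,\varphi)$ $k$-separates a set omitting at most $2^nn^{-C}$ words of $\{0,1\}^n$.

*Proof.* Put $R=\lceil n^\eta\max\{D,n^{k-1}/(L|G|)\}\rceil$. Call the pairs $(\beta,X_\beta)$ the *features* of $x$. Give every possible feature an independent uniform value $\zeta(\beta,X_\beta)\in\mathbb Z_R$, and define
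$$\Phi(x)=\Big(\tilde H(x),\ \ |\mu(x)|\bmod(2k+1),\ \ \sum_\beta\zeta(\beta,X_\beta)\Big).$$
Each marker of $x$ opens exactly one record. Hence $\Phi$ is a sum of functions of single coordinates of the state.

Call a pair of distinct words $x,y\in\mathcal X$ *live* if $d(x,y)\le k$ and $\Phi(x)=\Phi(y)$. By (S), a live pair has $\mu(x)\ne\mu(y)$. By Lemma 6(a) and the second entry of $\Phi$, these two sets have equal size. Thus every live pair is an exchange pair.

Each live pair defines a rule with support $\Lambda(x,y)$, which replaces the state of $x$ there by that of $y$. Set
$$w=6k,\qquad a=\lceil(C+3)/\eta\rceil,\qquad J=2^{wa},$$
and take $K$ from Lemma 3. These constants do not depend on $A$, so we may require $A\ge Kk+C+1$.

Call $x$ *safe* if every length-$n$ word within distance $Kk$ of it lies in $\mathcal X$. There are $O(2^nn^{-C-1})$ unsafe words. By Lemma 6(c), every walk of length at most $K$ from the state of a safe word passes through states of words in $\mathcal X$, with consecutive words at distance at most $k$. By additivity of $\Phi$, these consecutive words form live pairs.

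We now count sequences $x_0,\dots,x_p$ of words in $\mathcal X$, with $p\le K$, that form connected walks through live pairs. Write $\Delta_i=\mu(x_{i-1})\triangle\mu(x_i)$. Step $i$ is *fresh* if $x_i$ has a feature absent from all earlier words of the sequence.

Fix a prefix $x_0,\dots,x_{i-1}$ with $i\ge2$. Condition on the values of $\xi$ on $\Delta_1\cup\dots\cup\Delta_{i-1}$, and on the values of $\zeta$ on the features of the prefix. These values determine whether the steps of the prefix are live. There are three kinds of next step.

1. *$\Delta_i$ contains a marker $W$ outside all earlier $\Delta_j$.* The step is fresh, because the feature of $x_i$ at $\lambda(W)$ is new. Both $\xi(W)$ and the value of this feature are still independent and uniform. So the step is live with probability at most $1/(|G|R)$. Its support must meet one of at most $wK$ earlier labels, so Lemma 7(a) gives $\tilde O(n^{k-1}/L)$ choices. The expected number of live extensions is $\tilde O(n^{-\eta})$.

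2. *The step is fresh, but not of the first kind.* There are $O(1)$ choices for $\Delta_i$. Each determines $\mu(x_i)$ and the value of $H(x_i)$ required for liveness. By (D), there are $O(D)$ candidates. Each passes the $\zeta$ check with probability $1/R$. The expected number of live extensions is $O(n^{-\eta})$.

3. *The step is not fresh.* At most $wK$ coordinates have changed so far, and each has taken at most $K$ values. So there are $O(1)$ choices.

The first step is always of the first kind. It has no connectivity restriction, which costs an extra factor $|V|\le n$.

If a sequence has at most $a$ fresh steps, it uses at most $wa$ features not in $x_0$. Each of its states is determined by which of these features it has. So it visits at most $J$ states.

Multiply the conditional bounds above, and sum over the $O(1)$ patterns of step kinds. The expected number of sequences that visit more than $J$ states is at most
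$$2^n\cdot n\cdot\tilde O(n^{-\eta a})=\tilde O(2^nn^{-C-2}).$$
By Markov's inequality, with probability at least $3/4$ there are at most $2^nn^{-C-1}$ such sequences. In that event, discard their final words and all unsafe words.

By Lemma 3, the component of each remaining word has a proper colouring with $O(1)$ colours. Fix one colouring for each such component. Let $\varphi$ consist of this colour and the last two entries of $\Phi$. Two distinct remaining words at distance at most $k$ either differ in $\Phi$, or are adjacent and differ in colour. ∎

## 5. Proof of Theorem 1

In this section $\mathcal B=\{b\}$. We use the following induction statement.

> **$P(\rho)$.** For all $\eta,C>0$ and all large $n$, there are functions $v,h$ on $\{0,1\}^n$ taking at most $n^{1+\eta}$ and $n^{\rho-1+\eta}$ values respectively, and a set of at most $2^nn^{-C}$ *exceptional* words, such that $v$ 2-separates and $(v,h)$ 4-separates the other words.

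The statement $P(\rho)$ implies $r_2(n)\le(\rho+o(1))\log n$.

**Lemma 9.** $P(4)$ holds.

*Proof.* Pad with fewer than $b$ zeros, and write the word column by column in an array with $b$ rows. Declare the word exceptional if its first row has a run longer than $\lceil(C+2)\log n\rceil$.

Let $v$ record the Varshamov–Tenengolts checksum of the first row. For each other row $u$, let it also record $\sum u_i$ modulo $2$ and $\sum iu_i$ modulo $\lceil(C+2)\log n\rceil+1$. Then $v$ takes $\tilde O(n)$ values.

This is the construction of [9, Section V], with a larger run-length bound. A deletion burst removes one bit from each row. The first row can be decoded, and it locates the burst up to one run. The shifted checksums then recover the other rows [9, Lemma 4].

So the nonexceptional words with a given value of $v$ form a code correcting one deletion burst. By [9, Theorem 1], this code also corrects one insertion burst. Thus $v$ 2-separates the nonexceptional words.

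If $d(x,y)\le4$, then $y$ is within distance 1 of one of the $O(n^3)$ words $z$ with $d(x,z)\le3$. For each $z$, at most one nonexceptional such $y$ of length $n$ has $v(y)=v(x)$. Greedy colouring now gives $h$ with $O(n^3)$ values. ∎

The next lemma is the algebraic ingredient. Let $q$ be a power of two, fix $\theta\in\mathbb F_{q^2}\setminus\mathbb F_q$, and write $N(\beta)=\beta^{q+1}\in\mathbb F_q$ for $\beta\in\mathbb F_{q^2}$.

**Lemma 10.** There are no distinct $\beta_1,\dots,\beta_4\in\mathbb F_{q^2}$ and arbitrary $e_1,\dots,e_4\in\mathbb F_q$ such that
$$\sum\beta_i=0,\qquad \sum e_i=0,\qquad \sum N(\beta_i)=0,\qquad \sum\big(\theta\beta_iN(\beta_i)+e_i\beta_i\big)=0 .$$

*Proof.* By the first equation, the points are $\beta,\ \beta+a,\ \beta+a',\ \beta+a+a'$ with $a,a'$ distinct and nonzero. The third equation becomes $a{a'}^q+a^qa'=0$. Hence $a'=\gamma a$ for some $\gamma\in\mathbb F_q\setminus\{0,1\}$.

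Thus $\beta_i=\beta+\tau_ia$, where $\tau_i$ runs through $0,1,\gamma,1+\gamma$. The power sums of the $\tau_i$ of degrees $0,1,2$ vanish, and $\sum\tau_i^3=\gamma+\gamma^2\ne0$. Since
$$\beta_iN(\beta_i)=(\beta+\tau_ia)^2(\beta^q+\tau_ia^q),$$
the second and fourth equations give
$$a\Big(\theta N(a)(\gamma+\gamma^2)+\sum e_i\tau_i\Big)=0 .$$
This forces $\theta\in\mathbb F_q$, a contradiction. ∎

**Proposition 11.** Let $\rho\ge5/2$ and $1/3\le\alpha\le1/2$. Then $P(\rho)$ implies $P(\rho')$, where
$$\rho'=\max\{1+(\rho+2)\alpha,\ 3-\alpha\}.$$

*Proof.* Fix $C$ and a small $\eta$. Take $\kappa=4b$, and take $A$ large enough for Proposition 8 with both $k=2$ and $k=4$.

Let $q$ be the least power of two that is at least $n^{\alpha+3\eta}$. Since $\alpha\ge1/3$, there is an additive subgroup $V\subseteq\mathbb F_{q^2}$ with
$$n^{1-\alpha+\eta}\le|V|<2n^{1-\alpha+\eta}.$$
Use it as the label set in Section 3.

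*Hashing the class words.* For any constant $C'$, there are functions $v,h$ on all words of length at most $M$ such that:

- they take $O(M^{1+\eta})$ and $O(M^{\rho-1+\eta})$ values respectively;
- at each length, at most a fraction $M^{-C'}$ of the words are exceptional;
- $v$ 2-separates, and $(v,h)$ 4-separates, all nonexceptional words.

For lengths at least $\sqrt M$, apply $P(\rho)$ with exponent $2C'$. For each shorter length, greedy colouring gives $v$ with $O(M)$ values and no exceptions. The last paragraph of Lemma 9 then gives $h$ with $O(M^{3/2})$ values, which suffices because $\rho\ge5/2$. Finally, append the length modulo $4b+1$ to $v$. This separates nearby words of different lengths.

Regard the values of $v$ as elements of $\mathbb F_q$. Regard those of $h$ as elements of an $\mathbb F_2$-vector space $T$ of size $O(M^{\rho-1+\eta})$.

Let $\mathcal X$ be the set of regular words with no exceptional class word. A class word of a regular word is a concatenation of at most $c_0+1$ disjoint intervals of that word. There are $O(n^{2c_0+2})$ ordered choices of such intervals. For each fixed choice, a uniform $x$ gives a uniform concatenation. So for sufficiently large $C'$, the set $\mathcal X$ omits at most $2^nn^{-A}$ words.

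*The parity checks.* Write
$$\pi_\beta=\lfloor|x^\beta|/b\rfloor\bmod2,\qquad v_\beta=v(x^\beta),\qquad h_\beta=h(x^\beta).$$
Define
$$H'(x)=\sum_{\beta\in V}\big(\pi_\beta,\ \pi_\beta\beta,\ v_\beta\big)\ \in\ G'=\mathbb F_2\times V\times\mathbb F_q,$$
$$H''(x)=\sum_{\beta\in V}\big(\pi_\beta N(\beta),\ \ \pi_\beta\theta\beta N(\beta)+v_\beta\beta,\ \ h_\beta\big)\ \in\ G''=\mathbb F_q\times\mathbb F_{q^2}\times T .$$
The group sizes satisfy
$$n\le|G'|\le n^{1+O(\eta)},\qquad |G''|\le n^{(\rho+2)\alpha+O(\eta)} .$$

*Condition (S).* We claim that $H'$ satisfies (S) for $k=2$, and that $(H',H'')$ satisfies it for $k=4$.

Suppose that distinct $x,y\in\mathcal X$ violate the relevant claim. Put $k_\beta=d(x^\beta,y^\beta)$ and $e_\beta=v(x^\beta)-v(y^\beta)$. By Lemma 6(d),
$$1\le\sum_\beta k_\beta\le k.$$
Each edit flips $\pi_\beta$, so $\pi_\beta$ differs between the two words exactly when $k_\beta$ is odd. By the first check of $H'$, the number of such labels is even. By the second check, it is not two. Three cases remain.

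- *Exactly one class word changes, with $k_\beta\in\{2,4\}$.* The third check of $H'$ gives $e_\beta=0$. This is impossible if $k_\beta=2$. If $k_\beta=4$, the last check of $H''$ shows that $h$ agrees as well, contradicting 4-separation.
- *Two class words change, each at distance 2.* Then $e_\beta=e_{\beta'}\ne0$, and the middle check of $H''$ gives $e_\beta(\beta+\beta')=0$. This is impossible.
- *Four class words change, each at distance 1.* The checks give the four equations of Lemma 10, which have no solution.

For $k=2$, only the first case with $k_\beta=2$ can occur, and it uses only $H'$. This proves the claim.

*Condition (D).* For $k=2$, Lemma 7(b) gives $D=\tilde O(1)$ directly. For $k=4$, two words within distance 2 of the same $x^*$ are within distance 4 of each other. If they lie in $\mathcal X$ and have the same markers and the same hash, they coincide by (S). So again $D=\tilde O(1)$.

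*Conclusion.* Choose a uniform map $\xi=(\xi',\xi''):\mathcal M\to G'\times G''$. Apply Proposition 8 to $H'$ and $\xi'$ with $k=2$, and to $(H',H'')$ and $\xi$ with $k=4$. With probability at least $1/2$ both conclusions hold, giving functions $\varphi_2$ and $\varphi_4$. Put
$$v_{\rm new}=(\tilde H',\varphi_2),\qquad h_{\rm new}=(\tilde H'',\varphi_4).$$
These have the required separation properties outside at most $2\cdot2^nn^{-C}$ words.

The function $v_{\rm new}$ takes at most $n^{1+O(\eta)}$ values. The number of values of $h_{\rm new}$ is at most
$$|G''|\cdot\tilde O\Big(n^\eta\max\Big\{1,\frac{n^3}{L|G'||G''|}\Big\}\Big)\le n^{\max\{(\rho+2)\alpha,\ 2-\alpha\}+O(\eta)} .$$
Since $\eta$ and $C$ were arbitrary, $P(\rho')$ follows. ∎

*Proof of Theorem 1.* Lemma 9 and Proposition 11 with $\alpha=1/3$ give $P(3)$. For $\sqrt7<\rho\le3$, take $\alpha=2/(\rho+3)$, which lies in $[1/3,1/2]$. Then
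$$\rho'=\frac{3\rho+7}{\rho+3},\qquad\text{so}\qquad \rho'-\sqrt7=\frac{3-\sqrt7}{\rho+3}\,(\rho-\sqrt7).$$
The iterates decrease to $\sqrt7$, and $P(\rho)$ holds for each of them. Hence $\limsup_{n\to\infty} r_2(n)/\log n\le\sqrt7$. ∎

## 6. Proof of Theorem 2

Now $\mathcal B$ is arbitrary. Put $k=2t$, so that $r$ is a prime exceeding both $(k-2)!$ and $3k$. Let $q>k$ be prime.

Identify $\mathbb F_{q^r}$ linearly with $\mathbb F_q^r$. Split the coordinates into $s=\lceil r/(k-1)\rceil$ groups of size $k-1$, padding with zeros. Apply the norm $\mathbb F_{q^{k-1}}\to\mathbb F_q$ to each group. This defines a homogeneous polynomial map $\nu:\mathbb F_{q^r}\to\mathbb F_q^s$ of degree $k-1$ that vanishes only at zero. Put
$$\psi(\beta)=\big(1,\beta,\dots,\beta^{k-2},\nu(\beta)\big)\ \in\ G=\mathbb F_q\times\mathbb F_{q^r}^{\,k-2}\times\mathbb F_q^s .$$

Part (b) of the next lemma is essentially due to Yekhanin and Dumer [10]. We include a proof.

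**Lemma 12.** (a) Each $g\in G$ equals $\sum_\beta e_\beta\psi(\beta)$ for only $O_k(q^{k-2})$ vectors $(e_\beta)$ over $\mathbb F_q$ of weight at most $k-2$.

(b) Any $k$ of the vectors $\psi(\beta)$ are linearly independent over $\mathbb F_q$.

*Proof.* Fix $p\le k-2$ and nonzero $e_1,\dots,e_p\in\mathbb F_q$. Consider a system
$$\sum_{i=1}^p e_i\beta_i^j=g_j\qquad(1\le j\le p).\tag{1}$$
At a solution with distinct entries, the Jacobian determinant is $p!\prod e_i$ times a nonzero Vandermonde determinant. Such solutions are therefore isolated over the algebraic closure. By Bézout's bound on isolated solutions, there are at most $p!$ of them. Summing over $p$ and the $e_i$ proves (a).

For (b), the first $k-1$ entries of $\psi$ exclude relations with fewer than $k$ terms. Suppose $\sum_{i=1}^ke_i\psi(\beta_i)=0$, with distinct $\beta_i$ and nonzero $e_i$. Write $\beta_i=\beta_1+\tau_ia$, where $a=\beta_2-\beta_1$. Then $\tau_1=0$, $\tau_2=1$, and
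$$\sum_i e_i\tau_i^j=0\qquad(0\le j\le k-2).$$

So $(\tau_3,\dots,\tau_k)$ is one of at most $(k-2)!$ solutions with distinct entries of a system (1) defined over $\mathbb F_q$. Its Frobenius orbit consists of such solutions and has size $1$ or $r$. Since $r>(k-2)!$, all $\tau_i$ lie in $\mathbb F_q$.

Expanding $\nu(\beta_1+\tau a)$ as a polynomial in $\tau$ now gives
$$0=\sum_i e_i\nu(\beta_i)=\nu(a)\sum_i e_i\tau_i^{k-1}.$$
But $\nu(a)\ne0$, and the last sum is nonzero because the $k\times k$ Vandermonde matrix is invertible. This is a contradiction. ∎

*Proof of Theorem 2.* Put $\alpha=1/(kr+1)$ and $\kappa=kb$, and fix a small $\eta$. Take $C=1$ and $A$ as in Proposition 8.

Greedy colouring gives a function $v$ with $O(M^k)$ values that $k$-separates all words of length at most $M$. Choose a prime $q=\Theta(n^{k(\alpha+\eta)})$ large enough to regard these values as elements of $\mathbb F_q$.

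The label set $V=\mathbb F_{q^r}$ has size $\Theta(n^{1-\alpha+kr\eta})$, which is admissible in Section 3 for small $\eta$. Let $\mathcal X$ be the set of all regular words, and define
$$H(x)=\sum_{\beta\in V}v(x^\beta)\psi(\beta).$$
Condition (S) follows from Lemmas 6(d) and 12(b).

We next verify (D) with $D=q^k$. Fix $x$, $\mu'$ and $g$, and let $y$ be a word counted in (D). Cut $x$ and $y$ at their common markers, as in Lemma 6(a). The pieces of $x$ are determined by $\mu'$.

Call a piece *active* if $\sigma_i$ or $\sigma'_i$ contains a marker of $\mu(x)\triangle\mu'$. By Lemma 4(b), the active pieces receive at least two edits in total. They can be located in $\tilde O(1)$ ways, because each of these markers is near $\tilde O(1)$ positions of $x$. Each piece has $O(1)$ blocks, and hence length $\tilde O(L)$. So there are $\tilde O(L^k)$ possibilities for the word $x^*$ obtained by replacing only the active pieces.

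The word $x^*$ has the same sequence of markers as $y$, and corresponding blocks differ by at most $k-2$ edits in total. Every block of $x^*$ is a block of $x$ or of $y$. So its class words have length at most $M$, and the proof of Lemma 6(d) applies to $x^*$ and $y$. Consequently
$$e_\beta=v(y^\beta)-v\big((x^*)^\beta\big)$$
is nonzero exactly at the labels of the changed blocks, of which there are at most $k-2$.

The sum $\sum e_\beta\psi(\beta)=g-H(x^*)$ is prescribed. By Lemma 12(a), there are $O(q^{k-2})$ possibilities for $(e_\beta)$. Given its support, the remaining edits lie in $O(1)$ known blocks, which leaves $\tilde O(L^k)$ possibilities for $y$. The total is
$$\tilde O(L^{2k}q^{k-2})\le q^k,$$
which proves (D).

Proposition 8 now gives a function that $k$-separates all but $2^n/n$ words and takes
$$O\big(n^\eta\max\{q^k|G|,\ n^{k-1-\alpha}\}\big)$$
values. Since $k\ge4$ and $r>3k$, we have $k+1+s\le r$. Therefore
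$$q^k|G|=q^{k+1+s+(k-2)r}\le q^{(k-1)r}=n^{(k-1)(1-\alpha)+O(\eta)}\le n^{k-1-\alpha+O(\eta)} .$$
It follows that $r_t(n)\le(k-1-\alpha+O(\eta))\log n$ for large $n$. Letting $\eta\to0$ proves the theorem. ∎
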